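# Uniform bounds for higher-dimensional bilinear Hilbert transforms and the triangular Hilbert transform in the full Banach range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the bilinear Hilbert transform of Demeter and Thiele for all exponents $1<p_0,p_1,p_2<\infty$ with $\sum 1/p_v=1$. The bound holds in every dimension, for every Calderón–Zygmund kernel, and is uniform in the two matrices. This range is optimal for a uniform bound. In particular, the triangular Hilbert transform is bounded in the whole open Banach range. The same argument proves almost everywhere convergence of double ergodic averages for two commuting transformations.

## 1. Introduction

A *Calderón–Zygmund kernel* on $\mathbb R^d$ is a tempered distribution $K$ whose Fourier transform is a bounded function, of class $C^{d+4}$ away from $0$, with
$$\|K\|_{CZ}=\max_{|\alpha|\le d+4}\ \sup_{\xi\ne0}|\xi|^{|\alpha|}|\partial^\alpha\widehat K(\xi)|<\infty .$$
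Throughout, the exponents satisfy
$$1<p_0,p_1,p_2<\infty,\qquad \frac1{p_0}+\frac1{p_1}+\frac1{p_2}=1. \tag{1}$$

**Theorem 1.** Let $A_1,A_2:\mathbb R^d\to\mathbb R^n$ be linear maps with $\ker A_1\cap\ker A_2=\{0\}$. For Schwartz functions $f_v$ on $\mathbb R^n$,
$$\Big|\iint f_0(w)f_1(w+A_1t)f_2(w+A_2t)K(t)\,dt\,dw\Big|\le C\|K\|_{CZ}\prod_{v=0}^2\|f_v\|_{p_v}. \tag{2}$$
The constant depends only on $d$ and the exponents.

The condition on $\ker A_1\cap\ker A_2$ only ensures that the left side is defined. We deduce Theorem 1 from its triangular version.

**Theorem 2.** For Schwartz functions $F_v$ on $\mathbb R^d\times\mathbb R^d$,
$$\Big|\iiint F_0(x,y)F_1(y,z)F_2(z,x)K(x+y+z)\,dx\,dy\,dz\Big|\le C\|K\|_{CZ}\prod_{v=0}^2\|F_v\|_{p_v}.$$

**Theorem 3.** Let $T,S$ be commuting measure-preserving actions of $\mathbb Z^d$ on a probability space. If $f\in L^p$ and $g\in L^{p'}$, $1\le p\le\infty$, then
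$$N^{-d}\sum_{n\in\{1,\dots,N\}^d}f(T^n\omega)g(S^n\omega)$$
converges for almost every $\omega$.

### Previous results

* Demeter and Thiele [DT] studied (2) for $n=d=2$. They treated the nondegenerate case by the method of Lacey and Thiele [LT]. Their main results cover the degenerate Cases 2–5 for $2<p_v<\infty$, with constants depending on the matrices. After their Theorem 3.1 they predict the range (1).
* Their remaining Case 6 is the twisted paraproduct. Kovač [K] bounded it for $1<p_1,p_2<\infty$ with $1/p_1+1/p_2>1/2$, using Bernicot's fiberwise decomposition [Be] for part of this range. Becker, Durcik and Lin [BDL] classified the higher-dimensional forms and bounded further classes of them.
* For $n=d=1$ and $K=1/t$, the full range of uniform bounds is due to Uraltsev and Warchalski [UW], following work of Thiele, Grafakos and Li. In higher dimensions, Fraccaroli, Saari and Thiele [FST] proved uniform bounds for $2<p_v<\infty$ under a quasiconformality condition.
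* The 2026 preprints of OpenAI [O1, O2] prove Theorem 2 for $d=1$, $K=1/t$ and $p_0=p_1=p_2=3$, together with maximal and variational versions. By the method of rotations, this gives (2) uniformly at that one triple of exponents, for odd homogeneous kernels.
* For $d=1$, Theorem 3 is due to Bourgain [Bo] when $T$ and $S$ are powers of one transformation. Norm-variation estimates for general commuting $T,S$ are in [DKST].

### What is new

Theorem 1 proves the range predicted in [DT], for all of their cases at once and uniformly in the matrices. It supplies the missing range $1/p_1+1/p_2\le1/2$ for the twisted paraproduct. It also shows that the triangular Hilbert transform
$$\mathrm{p.v.}\int f(x+t,y)\,g(x,y+t)\,\frac{dt}t$$
maps $L^p\times L^q$ to $L^r$ whenever $1<p,q,r<\infty$ and $1/p+1/q=1/r$. Theorem 3 answers Question 6.1 of [DT]. To my knowledge, none of these statements was previously known.

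The range (1) cannot be enlarged in Theorem 1. Take $n=d$ and let $K$ be the kernel of a Riesz transform $\mathcal K$. The choices $(A_1,A_2)=(I,I),(I,0),(0,I)$ give, up to sign, the operators $\mathcal K(f_1f_2)$, $(\mathcal Kf_1)f_2$ and $f_1\mathcal Kf_2$. These exclude $p_v\in\{1,\infty\}$ and all target spaces $L^r$ with $r\le1$. Particular matrices can admit larger ranges, which we do not study.

### Method and credit

The following ideas come from [O1, O2]:

* a spectral energy for the two Gaussian-weighted matrices meeting at a vertex of the triangle;
* comparison of its Hessians with those of one-edge energies;
* the entrywise estimate for an input that varies with the scale, and the resulting count of increments.

They build on the telescoping arguments of [K, Du] and the trace formulation in [KTZ].

The main new step is Lemma 9, a square function estimate with only logarithmic loss for a function whose fiber averages are bounded. We prove it with a resolvent energy and Bernstein's polynomial inequality. Lemma 6 refines the mixed trace inequality of [O2] so that this estimate can be used. A fiberwise stopping time, in the spirit of [Be], then gives all exponents. No result of the cited papers is assumed.

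## 2. The Gaussian model

Implicit constants depend only on $d$, unless stated otherwise. By multilinearity we may take all input functions real. The index $v$ lies in $\mathbb Z/3\mathbb Z$. Put $g_s(x)=(2\pi s)^{-d/2}e^{-|x|^2/2s}$, so that $\widehat{g_s}(\xi)=e^{-s|\xi|^2/2}$.

Fix $i\in\{1,\dots,d\}$ and $\beta\ge1$. For $q=(q_0,q_1,q_2)\in(\mathbb R^d)^3$, let $\nabla_v$ and $\Delta_v$ act in $q_v$, and let $\partial_v$ be the $i$th component of $\nabla_v$. Define
$$\mathbf I[X]=\int_0^\infty\!\!\int X(q,s)\,g_{\beta s}(q_0+q_1+q_2)\,dq\,ds .$$
For bounded functions, where $F_0=F_0^s$ may depend on $s$, put
$$\Theta_i(q,s)=\sqrt s\,\partial_0\partial_1\partial_2\iiint F_0^s(x,y)F_1(y,z)F_2(z,x)\,g_s(x-q_0)g_s(y-q_1)g_s(z-q_2)\,dx\,dy\,dz,$$
$$\mathcal M=\mathcal M_{i,\beta}(F_0,F_1,F_2)=\mathbf I[\,|\Theta_i|\,].$$
The quantity $\mathcal M$ is subadditive in each input. Dilating space by $\rho$ and $s$ by $\rho^2$ multiplies it by $\rho^{2d}$.

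**Lemma 4.** Suppose $\widehat{k_s}(\xi)=m_s(\sqrt s\,\xi)$, where the $m_s$ are supported in a fixed compact subset of $\mathbb R^d\setminus\{0\}$. Then, with a constant depending on that set,
$$\int_0^\infty\Big|\iiint F_0^sF_1F_2\,k_s(x+y+z)\,dx\,dy\,dz\Big|\frac{ds}s\lesssim\sup_s\|m_s\|_{C^{d+4}}\sum_{i=1}^d\sum_{l\ge0}2^{-4l}\mathcal M_{i,4^l}.$$

*Proof.* Normalize the supremum to be $1$. Define $c_{i,s}$ by
$$\widehat{c_{i,s}}(\xi/\sqrt s)=\sqrt{-1}\,\xi_i\,m_s(\xi)\,e^{3|\xi|^2/2}\Big/\sum_j\xi_j^4 .$$
Then $k_s=\sum_i s^{3/2}(\partial_{x_i}^3g_{3s})*c_{i,s}$. Hence the triple integral equals
$$-s\sum_i\int\Theta_i(q,s)\,c_{i,s}(q_0+q_1+q_2)\,dq .$$
Integration by parts in the inverse Fourier transform gives
$$|c_{i,s}(t)|\lesssim s^{-d/2}(1+|t|/\sqrt s)^{-d-4}\lesssim\sum_{l\ge0}2^{-4l}g_{4^ls}(t).\qquad\square$$

It therefore suffices to bound $\mathcal M$ with growth $\beta^{3/2}$. The central estimate is the following.

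**Proposition 5.** Let $H\ge2$, $1\le J\le H$, $H^{-1}\le\alpha\le H$ and $a>0$. Let $F_0^s,F_1,F_2$ be measurable and supported in a fixed bounded set. Assume $F_0^s(x,y)$ is smooth in $s$, with each $s$-derivative uniformly bounded on compact subintervals of $(0,\infty)$. Suppose:

* **(a)** $\|F_1\|_\infty^2\le\alpha$, $\ \|F_2\|_\infty^2\le\alpha^{-1}$, and $\|F_1\|_2^2,\|F_2\|_2^2\le a$.
* **(b)** $\|F_0^s\|_\infty\le H$, $\ \|F_0^s\|_1\le a$, and $\int_0^\infty\|\partial_sF_0^s\|_1\,ds\le Ja$.
* **(c)** On every ball of radius $\sqrt s$, each function $|F_0^s(\cdot,y)|$ has average at most $\alpha$, and each function $|F_0^s(x,\cdot)|$ has average at most $\alpha^{-1}$.

Then
$$\mathcal M\lesssim a\,\beta^{3/2}J^{1/2}(\log H)^2 .$$

Sections 3 and 4 prove this proposition.

## 3. A trace inequality

All matrices are real and finite, and $*$ denotes the transpose. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm.

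For a parameter $\tau>0$, a matrix $T\ge0$ and a symmetric matrix $X$, define
$$\mathcal H_T(X)=\int_0^\infty\operatorname{tr}\big(X(T+r)^{-1}X(T+r)^{-1}\big)\,\varrho(r)\,dr,\qquad\varrho(r)=\min(1,\sqrt r/\tau).$$
Inversion reverses the order of positive matrices, and $\operatorname{tr}(XPXQ)$ is increasing in each of $P,Q\ge0$. Therefore
$$T'\ge cT,\quad 0<c\le1\quad\Longrightarrow\quad\mathcal H_{T'}(X)\le c^{-2}\mathcal H_T(X). \tag{3}$$

In an eigenbasis of $T$ with eigenvalues $t_j$, and with the convention $\infty\cdot0=0$,
$$\mathcal H_T(X)=\sum_{j,k}h(t_j,t_k)X_{jk}^2,\qquad h(t,t')=\int_0^\infty\frac{\varrho(r)\,dr}{(t+r)(t'+r)}.$$
Restricting the integral to $r\ge\lambda$ gives
$$h(t,t')\ge\frac1{2\max(\lambda,\tau\sqrt\lambda)}\qquad\text{if }\lambda>0\text{ and }t,t'\le\lambda. \tag{4}$$

**Lemma 6.** Let $W_v,N_v$ be square matrices of the same size, with $N_v$ symmetric and $\|N_v\|\le\nu$. Put
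$$R_v=[\,W_{v-1}^*\ \ W_v\,],\qquad D=\sum_v\mathcal H_{R_v^*R_v}(R_v^*N_vR_v).$$
Then
$$|\operatorname{tr}(N_0W_0N_1W_1N_2W_2)|\lesssim\nu D^{1/2}\big(\|W_0N_1W_1\|_{\rm HS}+\|W_2N_0W_0\|_{\rm HS}\big)+\nu\tau D .$$

*Proof.* Write $\{X\}=\operatorname{tr}(X_0W_0X_1W_1X_2W_2)$. Suppose $X_v=L_v+L_v^*+Z_v$ with $\|X_v\|,\|Z_v\|\le\nu$. Expanding $X_2$, then $X_1$, then $X_0$, we get
$$\begin{aligned}\{X\}-\{Z\}={}&\operatorname{tr}\big(X_0[W_0X_1W_1][L_2W_2]\big)+\operatorname{tr}\big([W_2X_0W_0]X_1[W_1L_2^*]\big)\\&+\operatorname{tr}\big([W_2X_0W_0][L_1W_1]Z_2\big)+\operatorname{tr}\big(X_0[W_0L_1^*][W_1Z_2W_2]\big)\\&+\operatorname{tr}\big([L_0W_0]Z_1[W_1Z_2W_2]\big)+\operatorname{tr}\big([W_2L_0^*][W_0Z_1W_1]Z_2\big).\end{aligned}$$
Estimate the bracketed factors in Hilbert–Schmidt norm. This gives
$$|\{X\}-\{Z\}|\lesssim\nu\max_v\|L_vR_v\|_{\rm HS}\Big(\|W_0X_1W_1\|_{\rm HS}+\|W_2X_0W_0\|_{\rm HS}+\max_v\|R_v^*Z_vR_v\|_{\rm HS}\Big). \tag{5}$$

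Fix $v$, drop it from the notation, and work in an eigenbasis of $RR^*$ with eigenvalues $t_j$. By the singular value decomposition, this vertex contributes
$$\sum_{t_j,t_k>0}h(t_j,t_k)\,t_jt_kN_{jk}^2$$
to $D$. Put $\lambda_{jk}=\max(t_j,t_k)$. Say that $(j,k)$ has class $0$ if $\lambda_{jk}>\tau^2$, and class $m\ge1$ if $4^{-m}\tau^2<\lambda_{jk}\le4^{1-m}\tau^2$. Let $D_m$ be the contribution of class $m$ to $D$, summed over the three vertices.

Let $N^0=N$. For $m\ge1$, let $N^m=P_mNP_m$, where $P_m$ is the spectral projection of $RR^*$ onto $[0,4^{1-m}\tau^2]$. Then $\|N^m\|\le\nu$ and
$$N^m=L^m+(L^m)^*+N^{m+1},$$
where $L^m_{jk}=t_jN_{jk}/(t_j+t_k)$ on class $m$ and $L^m_{jk}=0$ elsewhere.

By (4), on class $m$ we have $\lambda_{jk}^{-1}\le2^{m+1}h(t_j,t_k)$. If $m\ge1$, we also have $1\le2^{2-m}\tau^2h(t_j,t_k)$. Hence
$$\|L^mR\|_{\rm HS}^2=\sum_{j,k}(L^m_{jk})^2t_k\le2^{m+1}D_m\qquad(m\ge0),$$
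$$\|R^*N^mR\|_{\rm HS}^2\le4\tau^2\sum_{l\ge m}2^{-l}D_l\qquad(m\ge1).$$

Apply (5) with $X=N^m$ and $Z=N^{m+1}$. The difference for $m=0$ satisfies the claimed bound. For $m\ge1$, since $W_{v-1}N_v^mW_v$ is a block of $R_v^*N_v^mR_v$, the difference is at most a constant times
$$\nu\tau D_m^{1/2}\Big(\sum_{l\ge m}2^{m-l}D_l\Big)^{1/2}.$$
By Cauchy–Schwarz these terms sum to $O(\nu\tau D)$. Finally, $N_v^mR_v=0$ for large $m$, so then $\{N^m\}=0$. $\square$

## 4. Proof of Proposition 5

### 4.1. Reduction to matrices

By dilation, assume $a=1$. By monotone convergence, restrict $\mathbf I$ to a compact interval $[s_-,s_+]\subset(0,\infty)$. All bounds will be independent of this interval.

Replace each input by its averages on products of dyadic cubes of a fixed side length at most $\sqrt{s_-}$. This preserves (a) and (b), and preserves (c) up to a constant. As the side length tends to zero, $\Theta_i$ converges pointwise. By Fatou's lemma it suffices to treat these step functions.

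We identify each step function with its matrix of values. In this section, $x,y,z$ range over a fixed finite set of cubes whose products cover all supports. Define positive diagonal matrices $\gamma_v,\mu_v$ with entries
$$\gamma_v(x)=\int_xg_s(t-q_v)\,dt,\qquad\mu_v(x)=\int_xg_{2s}(t-q_v)\,dt .$$
Their traces are at most $1$, and
$$\gamma_v\le2^{d/2}\mu_v,\qquad|\partial_v\gamma_v|\lesssim s^{-1/2}\mu_v. \tag{6}$$
Cover $\mathbb R^d$ by a lattice of balls of radius $\sqrt s$ and use (c). After dividing $F_0$ by a constant, we have
$$\sum_x|F_0^s(x,y)|(\mu_0+\gamma_0)(x)\le\alpha,\qquad\sum_y|F_0^s(x,y)|(\mu_1+\gamma_1)(y)\le\alpha^{-1}. \tag{7}$$

Integrating first in $q_2$ shows that, for every step function $F$ and every $t>0$,
$$\int\sum_{x,y}F(x,y)\mu_0(x)\gamma_1(y)\,g_t(q_0+q_1+q_2)\,dq=\int_{\mathbb R^{2d}}F. \tag{8}$$
The same holds for the pair of weights $\gamma_1,\mu_2$.

### 4.2. An integration lemma

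Put $b=\beta+5$ and
$$\mathcal L=2\Delta_0+\Delta_1+2\Delta_2-2\partial_s,\qquad\mathcal P=\mathcal L-b\,\nabla_0\cdot\nabla_2 .$$
The operator $\mathcal L$ annihilates the entries of $\mu_0$, $\gamma_1$ and $\mu_2$.

**Lemma 7.** Let $e(q,s)\ge0$ be smooth, with $\int e(q,s)g_t(q_0+q_1+q_2)\,dq\le E$ for all $s\in[s_-,s_+]$ and $t>0$. If $X,Y\ge0$ and $X\le\mathcal Pe+Y$, then $\mathbf I[X]\le2E+\mathbf I[Y]$.

*Proof.* Let $\omega=g_{\beta s}(q_0+q_1+q_2)$. The formal adjoint of $\mathcal P$ satisfies
$$\mathcal P^*\omega=(5+\beta-b)(\Delta g_{\beta s})(q_0+q_1+q_2)=0 .$$
Multiply the inequality by $\omega\,\chi(q/\rho)$, where $0\le\chi\le1$ is a smooth compactly supported cutoff equal to $1$ near $0$, and integrate by parts. The boundary terms in $s$ total at most $2E$. For $\rho\ge1$,
$$|\mathcal P^*(\omega\chi(\cdot/\rho))|\le C(s_-,\beta)\,\rho^{-1}g_{2\beta s}(q_0+q_1+q_2),$$
so the interior term tends to zero as $\rho\to\infty$. Conclude by Fatou's lemma. $\square$

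### 4.3. A logarithmic energy

For step functions $F=F^s$ and $G$, with $F$ smooth in $s$ and $G$ independent of $s$, put
$$U=\mu_0^{1/2}F\gamma_1^{1/2},\quad V=\gamma_1^{1/2}G\mu_2^{1/2},\quad A=U^*U,\quad B=VV^*,\quad S=\begin{pmatrix}UU^*&UV\\V^*U^*&V^*V\end{pmatrix}.$$
Also put $\sigma_F=\sum_{x,y}|\partial_sF(x,y)|\mu_0(x)\gamma_1(y)$. By (8),
$$\mathbf I[\sigma_F]\le\int\|\partial_sF^s\|_1\,ds.$$
A quadratic form applied to a gradient means the sum over its $d$ components.

**Lemma 8.** Let $0<\tau\le1/H$. Suppose $|F|,|G|\le H$, $\ \|F^s\|_2,\|G\|_2\le1$, and
$$H\sup_s\|F^s\|_\infty\int\|\partial_sF^s\|_1\,ds\le\tau. \tag{9}$$
Then
$$\mathbf I[\mathcal H_A(\nabla_0A)+\mathcal H_B(\nabla_2B)]\lesssim\log(1/\tau),\qquad\mathbf I[\mathcal H_S(\nabla_1S)]\lesssim\beta\log(1/\tau).$$

*Proof.* By monotone convergence, it suffices to prove this with the integral defining $\mathcal H$ restricted to $r>\varepsilon$, uniformly in $\varepsilon>0$. Property (3) remains valid. Define $\phi$ by $\phi(0)=0$ and
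$$\phi'(t)=\int_\varepsilon^\infty\Big(\frac1r-\frac1{t+r}\Big)\varrho(r)\,dr .$$
It is smooth near $[0,\infty)$. Differentiating the resolvent shows that the Hessian of $T\mapsto\operatorname{tr}\phi(T)$ is $\mathcal H_T$. For $t\ge0$,
$$0\le\phi'(t)\le\min\big(\pi\sqrt t/\tau,\ 2+\log(1+t/\tau^2)\big). \tag{10}$$

Let $T=A+B$. The matrices $T$ and $S$ have the same nonzero eigenvalues, so we may set
$$e=\operatorname{tr}\phi(T)=\operatorname{tr}\phi(S).$$
Since $\operatorname{tr}T\le2H^2$, we have $0\le e\lesssim\log(1/\tau)\operatorname{tr}T$. By (8), Lemma 7 applies with $E\lesssim\log(1/\tau)$.

The weights $\mu_0,\gamma_1,\mu_2$ depend on different centers and are annihilated by $\mathcal L$. So the chain rule for $\mathcal Le$ leaves only the second derivative in each separate weight and the first derivative in $F$. Now $T$ is linear in $(\mu_0,\mu_2)$, and $S$ is linear in $\gamma_1$. With $\dot U=\mu_0^{1/2}(\partial_sF)\gamma_1^{1/2}$, we obtain
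$$\mathcal Le=2\mathcal H_T(\nabla_0A)+\mathcal H_S(\nabla_1S)+2\mathcal H_T(\nabla_2B)-4\sum_{x,y}\dot U_{xy}\,(U\phi'(T))_{xy}. \tag{11}$$

Row $x$ of $U$ has norm at most $\|F^s\|_\infty\mu_0(x)^{1/2}$. By (10), column $y$ of $\phi'(T)$ has norm at most
$$\pi\tau^{-1}T_{yy}^{1/2}\lesssim\tau^{-1}H\gamma_1(y)^{1/2}.$$
Thus the last term of (11) is $O(\tau^{-1}H\|F^s\|_\infty\sigma_F)$. By (9), its absolute value has $\mathbf I$-integral $O(1)$.

If we replace $G$ or $F$ by zero, then $\nabla_0\cdot\nabla_2e=0$. In these two cases, (11) and Lemma 7 give the estimates for $A$ and $B$ respectively.

In general, $\nabla_0\cdot\nabla_2e$ is the bilinear form associated with $\mathcal H_T$, evaluated at $\nabla_0A$ and $\nabla_2B$. Since $T\ge A$ and $T\ge B$, Cauchy–Schwarz and (3) give
$$2|\nabla_0\cdot\nabla_2e|\le\mathcal H_A(\nabla_0A)+\mathcal H_B(\nabla_2B).$$
Another application of (11) and Lemma 7 gives the estimate for $S$. $\square$

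From now on, $\kappa=H^{-3}$. Lemma 8 applies to $(F,G)=(\kappa F_0,F_1)$ with $\tau=\kappa$, because $H\cdot\kappa H\cdot\kappa J\le\kappa$ and $\|\kappa F_0^s\|_2^2\le\kappa^2H\le1$.

### 4.4. The square function estimate

In this subsection, $U,V,B$ are formed from the unscaled pair $(F,G)=(F_0,F_1)$.

**Lemma 9.** $\quad\mathbf I\big[\|\partial_1(UV)\|_{\rm HS}^2\big]\lesssim\beta^2J(\log H)^3$.

*Proof.* By (7) and Schur's test, $\|U\|\le1$.

*Step 1: a crude bound.* Apply Lemma 8 to $(\kappa F_0,F_1)$ with $\tau=\kappa$. All eigenvalues involved are at most $2H^2$, so $h\ge1/(4H^2)$ by (4). Undoing the factors $\kappa$ gives
$$\mathbf I\big[\|\nabla_0(U^*U)\|_{\rm HS}^2+\|\nabla_1(UU^*)\|_{\rm HS}^2+\|\nabla_1(UV)\|_{\rm HS}^2\big]\lesssim\beta H^{15}. \tag{12}$$

*Step 2: a resolvent energy.* Fix $0<\theta\le1/2$ and put
$$\mathcal R=(1-\theta^2U^*U)^{-1},\qquad e=\operatorname{tr}(\mathcal RB).$$
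Then $0\le e\le\frac43\operatorname{tr}B$, so Lemma 7 applies with $E=4/3$.

To compute $\mathcal Le$, we write $e$ as a maximum. For vectors $\xi=(u(y),\tilde u(x))$ define
$$\Gamma(\xi)=\sum_yu(y)^2\gamma_1(y)+\sum_x\tilde u(x)^2\mu_0(x)-2\theta\sum_{x,y}F(x,y)\tilde u(x)u(y)\mu_0(x)\gamma_1(y),$$
$$\Psi_z(\xi)=2\sum_yG(y,z)u(y)\gamma_1(y)-\Gamma(\xi).$$
Since $\|U\|\le1$,
$$\Gamma(\xi)\ge\tfrac12\sum_yu(y)^2\gamma_1(y)+\tfrac12\sum_x\tilde u(x)^2\mu_0(x). \tag{13}$$
Hence $\Psi_z$ has a unique maximizer $\xi_z=(u(\cdot,z),\tilde u(\cdot,z))$, which is smooth in $(q,s)$. In matrix notation, the equations for the maximizers are
$$u=G+\theta F^*\mu_0\tilde u,\qquad\tilde u=\theta F\gamma_1u. \tag{14}$$
Write $Q_z=\Psi_z(\xi_z)=\sum_yG(y,z)u(y,z)\gamma_1(y)$. Then
$$\gamma_1^{1/2}u\,\mu_2^{1/2}=\mathcal RV,\qquad\mu_0^{1/2}\tilde u\,\mu_2^{1/2}=\theta U\mathcal RV,\qquad e=\sum_zQ_z\,\mu_2(z). \tag{15}$$

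By (a), (7) and (14), the entrywise supremum norms satisfy
$$\|u\|_\infty\le\alpha^{1/2}+\theta\alpha\|\tilde u\|_\infty,\qquad\|\tilde u\|_\infty\le\theta\alpha^{-1}\|u\|_\infty .$$
Thus $\|u\|_\infty\le\frac43\alpha^{1/2}$ and
$$\|u\|_\infty\|\tilde u\|_\infty\le1. \tag{16}$$

Let $\partial$ be the derivative in any one scalar parameter. Differentiating the stationarity equation for $\xi_z$ gives
$$\partial Q_z=(\partial\Psi_z)(\xi_z),\qquad\partial^2Q_z=(\partial^2\Psi_z)(\xi_z)+2\Gamma(\partial\xi_z),$$
where derivatives of $\Psi_z$ are taken with $\xi$ fixed. The operator $\mathcal L$ annihilates $\mu_0(x)$, $\gamma_1(y)$ and their product. Therefore
$$\mathcal LQ_z=4\Gamma(\nabla_0\xi_z)+2\Gamma(\nabla_1\xi_z)-4\theta\sum_{x,y}\partial_sF(x,y)\,\tilde u(x,z)u(y,z)\mu_0(x)\gamma_1(y).$$
Since $Q_z$ does not depend on $q_2$, we have $\mathcal Le=\sum_z\mu_2(z)\mathcal LQ_z$. Now (13), (15) and (16) give
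$$\mathcal Le\ge2\|\nabla_0(\mathcal RV)\|_{\rm HS}^2+\|\nabla_1(\theta U\mathcal RV)\|_{\rm HS}^2-2\sigma_F. \tag{17}$$

*Step 3: the mixed derivative.* In this step, use $\mathcal H$ with $\tau=H^{-8}$. Lemma 8 for the pair $(0,G)$ gives
$$\mathbf I[\mathcal H_B(\nabla_2B)]\lesssim\log H.$$
The matrix $\mathcal R$ does not depend on $q_2$, and $V$ does not depend on $q_0$. So $\nabla_0\cdot\nabla_2e=\operatorname{tr}(\nabla_0\mathcal R\cdot\nabla_2B)$.

Evaluate this trace in an eigenbasis of $B$, with eigenvalues $t_j$. By (4), $(t_j+t_k+\tau^2)^{-1}\le2h(t_j,t_k)$. Hence
$$\begin{aligned}b\,|\nabla_0\cdot\nabla_2e|&\le\sum_{j,k}(t_j+t_k+\tau^2)\,|(\nabla_0\mathcal R)_{jk}|^2+b^2\mathcal H_B(\nabla_2B)\\&=2\|\nabla_0(\mathcal RV)\|_{\rm HS}^2+\tau^2\|\nabla_0\mathcal R\|_{\rm HS}^2+b^2\mathcal H_B(\nabla_2B).\end{aligned}$$
The first term is absorbed by the first term of (17). For the second, use $\nabla_0\mathcal R=\theta^2\mathcal R\,\nabla_0(U^*U)\,\mathcal R$ and $\|\mathcal R\|\le4/3$. We obtain
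$$\|\nabla_1(\theta U\mathcal RV)\|_{\rm HS}^2\le\mathcal Pe+2\sigma_F+H^{-16}\|\nabla_0(U^*U)\|_{\rm HS}^2+b^2\mathcal H_B(\nabla_2B).$$
By Lemma 7 and (12), uniformly in $\theta$,
$$\mathbf I\big[\|\partial_1(\theta U\mathcal RV)\|_{\rm HS}^2\big]\lesssim J+\beta^2\log H. \tag{18}$$

*Step 4: the linear coefficient.* Let $\mathfrak H$ be the real Hilbert space with norm $\|X\|_{\mathfrak H}=\mathbf I[\|X\|_{\rm HS}^2]^{1/2}$. Expanding the resolvent gives
$$\partial_1(\theta U\mathcal RV)=\sum_{k\ge0}\theta^{2k+1}C_k,\qquad C_k=\partial_1\big((UU^*)^kUV\big).$$
Since $\|U\|\le1$ and $\|V\|\le H$,
$$\|C_k\|_{\rm HS}\le kH\|\partial_1(UU^*)\|_{\rm HS}+\|\partial_1(UV)\|_{\rm HS}.$$
This justifies the termwise differentiation. Together with (12), it gives $\|C_k\|_{\mathfrak H}\lesssim(k+1)\beta^{1/2}H^9$.

Take $m=\lceil9\log_2H\rceil$. The terms with $k\ge m$ have total $\mathfrak H$-norm $O(\beta^{1/2})$. By (18), the odd polynomial $P(\theta)=\sum_{k<m}\theta^{2k+1}C_k$ therefore satisfies
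$$\sup_{|\theta|\le1/2}\|P(\theta)\|_{\mathfrak H}\lesssim\beta(J\log H)^{1/2}.$$
Bernstein's inequality states that a real polynomial $p$ of degree at most $2m$ satisfies $|p'(0)|\le4m\sup_{|\theta|\le1/2}|p(\theta)|$. Apply it to the inner product of $P$ with an arbitrary unit vector of $\mathfrak H$. This gives $\|C_0\|_{\mathfrak H}\lesssim m\beta(J\log H)^{1/2}$, which is the claim. $\square$

### 4.5. Conclusion

Apply Lemma 6 with $\tau=\kappa$ and
$$W_0=\kappa\,\mu_0^{1/2}F_0^s\mu_1^{1/2},\quad W_1=\mu_1^{1/2}F_1\mu_2^{1/2},\quad W_2=\mu_2^{1/2}F_2\mu_0^{1/2},\quad N_v=\mu_v^{-1}\partial_v\gamma_v .$$
By (6) we may take $\nu\lesssim s^{-1/2}$. Since $\kappa\Theta_i=\sqrt s\operatorname{tr}(N_0W_0N_1W_1N_2W_2)$,
$$|\Theta_i|\lesssim D^{1/2}\big(\|\kappa^{-1}W_0N_1W_1\|_{\rm HS}+\|\kappa^{-1}W_2N_0W_0\|_{\rm HS}\big)+D. \tag{19}$$

Let $S$ be the matrix of Lemma 8 for the pair $(\kappa F_0,F_1)$. Then $R_1^*N_1R_1=\partial_1S$, and $R_1^*R_1\ge2^{-d/2}S$ by (6). By (3) and Lemma 8, vertex $1$ contributes $O(\beta\log H)$ to $\mathbf I[D]$. The other two vertices are handled by the pairs $(\kappa F_0^*,F_2^*)$ and $(F_1,F_2)$, since $\mathbf I$ is invariant under permutations of the centers. Thus
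$$\mathbf I[D]\lesssim\beta\log H .$$

Next, $\kappa^{-1}W_0N_1W_1$ is exactly the matrix $\partial_1(UV)$ of Lemma 9. Interchanging $x$ and $y$ replaces $(F_0,F_1,F_2,\alpha)$ by $(F_0^*,F_2^*,F_1^*,\alpha^{-1})$ and preserves all hypotheses. So Lemma 9 also bounds $\kappa^{-1}W_2N_0W_0$. Integrating (19) and using Cauchy–Schwarz,
$$\mathcal M\lesssim(\beta\log H)^{1/2}\cdot\beta J^{1/2}(\log H)^{3/2}+\beta\log H .$$
This proves Proposition 5. $\square$

## 5. Proofs of Theorems 1 and 2

The variables $x,y,z$ again range over $\mathbb R^d$.

**Proposition 10.** Let $F_v$ be Borel functions with bounded support, independent of $s$, with $|F_v|\le1_{E_v}$ and $0<|E_v|<\infty$. Put $m=\min_v|E_v|$ and $M=\max_v|E_v|$. Then
$$\mathcal M(F_0,F_1,F_2)\lesssim\beta^{3/2}\,m\log^4(2M/m).$$

*Proof.* By cyclic symmetry and dilation, assume $m=|E_0|=1$. Put $\ell=\lceil\log_2(2M)\rceil$.

*Decomposition of $F_1$ and $F_2$.* Let $\Omega_j$ be the set where the uncentered maximal function of $F_0$ in the first variable exceeds $2^{-j}$. Define $\Omega'_k$ in the same way using the second variable. Then $\Omega_0=\Omega_0'=\emptyset$. The weak $(1,1)$ inequality on each fiber gives $|\Omega_j|\lesssim2^j$ and $|\Omega_k'|\lesssim2^k$.

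Write $F_1=\sum_{j=0}^\ell F_{1,j}$. For $j<\ell$, the piece $F_{1,j}$ is the restriction of $F_1$ to the set where $(-y-z,y)\in\Omega_{j+1}\setminus\Omega_j$, and $F_{1,\ell}$ is the remainder. Decompose $F_2=\sum_{k=0}^\ell F_{2,k}$ similarly, using $(x,-x-z)$ and the sets $\Omega'_k$. Then:

* $F_{1,j}$ is nonzero on a set of measure $O(2^j)$, and vanishes when $(-y-z,y)\in\Omega_j$.
* $F_{2,k}$ is nonzero on a set of measure $O(2^k)$, and vanishes when $(x,-x-z)\in\Omega'_k$.

It suffices to prove $\mathcal M(F_0,F_{1,j},F_{2,k})\lesssim\beta^{3/2}\ell^2$ for each pair $j,k$.

*Stopping $F_0$.* Let $r(x,y)$ be the supremum of the radii $\rho$ for which at least one of the following holds:

* the average of $|F_0(\cdot,y)|$ on the ball $B(x,\rho)$ exceeds $2^{-j}$;
* the average of $|F_0(x,\cdot)|$ on the ball $B(y,\rho)$ exceeds $2^{-k}$.

Put $r(x,y)=0$ if there is no such radius. The function $r$ is finite, and it is measurable because rational radii suffice. If $|x+y+z|<r(x,y)$, then $(-y-z,y)\in\Omega_j$ or $(x,-x-z)\in\Omega_k'$. Hence
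$$F_{1,j}(y,z)F_{2,k}(z,x)=0\qquad\text{if }|x+y+z|<r(x,y). \tag{20}$$
Choose a smooth nonincreasing function $\zeta$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$F_0^s(x,y)=F_0(x,y)\,\zeta\big(r(x,y)/\sqrt s\big).$$

*The discarded part.* The difference $F_0-F_0^s$ vanishes for $s\ge r^2$. Use $|\nabla g_s|\lesssim s^{-1/2}g_{2s}$, integrate in $q$, and apply (20):
$$\mathcal M(F_0-F_0^s,F_{1,j},F_{2,k})\lesssim\iint|F_0(x,y)|\int_0^{r(x,y)^2}\!\!\int_{|t|\ge r(x,y)}g_{(\beta+6)s}(t)\,dt\,\frac{ds}s\,dx\,dy .$$
By Chebyshev's inequality the innermost integral is $O(\beta s/r^2)$. So this part is $O(\beta)$.

*The main part.* We have $|F_0^s|\le|F_0|$ and $\int_0^\infty|\partial_sF_0^s|\,ds\le|F_0|$.

Suppose a ball of radius $\sqrt s$ contains a point $x$ with $F_0^s(x,y)\ne0$. Then $r(x,y)<2\sqrt s$, and the ball is contained in $B(x,2\sqrt s)$. So the average of $|F_0^s(\cdot,y)|$ on any ball of radius $\sqrt s$ is at most $2^{d-j}$. Likewise, the averages in the second variable are at most $2^{d-k}$.

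Set
$$a=2^{(j+k)/2},\qquad\alpha=2^{(k-j)/2},\qquad H=2^\ell,\qquad J=1.$$
After division by a constant, the functions $aF_0^s$, $\alpha^{1/2}F_{1,j}$ and $\alpha^{-1/2}F_{2,k}$ satisfy the hypotheses of Proposition 5. Thus
$$a\,\mathcal M(F_0^s,F_{1,j},F_{2,k})\lesssim a\,\beta^{3/2}\ell^2.\qquad\square$$

### Proof of Theorem 2

Constants may now depend on the exponents. First let $F_v$ be bounded with bounded support. Let $a_{v,k}$ be the value at $2^{k-1}$ of the decreasing rearrangement of $|F_v|$. Split $F_v$ according to the sets $\{a_{v,k+1}<|F_v|\le a_{v,k}\}$, $k\in\mathbb Z$. These sets have measure at most $2^k$, and
$$\sum_k2^ka_{v,k}^{p_v}\lesssim\|F_v\|_{p_v}^{p_v}.$$
Put $\delta=\max_vk_v-\min_vk_v$ and $\epsilon=\min_v1/p_v$. Proposition 10, applied with sets of measure exactly $2^{k_v}$, gives
$$\mathcal M\lesssim\beta^{3/2}\sum_{k_0,k_1,k_2}(1+\delta)^42^{-\epsilon\delta}\prod_v2^{k_v/p_v}a_{v,k_v}\lesssim\beta^{3/2}\prod_v\|F_v\|_{p_v}. \tag{21}$$
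For the last step, fix $k_1-k_0$ and $k_2-k_0$ and use Hölder's inequality in $k_0$. By truncation and Fatou's lemma, (21) holds for Schwartz functions.

Choose a smooth radial $\eta\ge0$, supported in an annulus, with $\int_0^\infty\eta(\sqrt s\,\xi)\,ds/s=1$ for $\xi\ne0$. Define $\widehat{k_s}(\xi)=\eta(\sqrt s\,\xi)\widehat K(\xi)$. Then $K=\int_0^\infty k_s\,ds/s$ as a tempered distribution. Lemma 4 applies with $\sup_s\|m_s\|_{C^{d+4}}\lesssim\|K\|_{CZ}$. Since $\sum_l2^{-4l}(4^l)^{3/2}<\infty$, the theorem follows from (21). $\square$

### Proof of Theorem 1

We use a standard transference argument; compare [KTZ, Appendix B]. Let $\chi(x,y)=e^{-(|x|^2+|y|^2)/\rho^2}$. For $w\in\mathbb R^n$ put
$$\begin{aligned}F_0^w(x,y)&=f_0(w-A_1x-A_2y)\,\chi(x,y),\\F_1^w(y,z)&=f_1(w+A_1(y+z)-A_2y)\,\chi(y,z),\\F_2^w(z,x)&=f_2(w-A_1x+A_2(x+z))\,\chi(z,x).\end{aligned}$$
With $w'=w-A_1x-A_2y$ and $t=x+y+z$, the arguments of $f_0,f_1,f_2$ are $w'$, $w'+A_1t$ and $w'+A_2t$. The function
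$$\Phi(t)=\int f_0(w')f_1(w'+A_1t)f_2(w'+A_2t)\,dw'$$
is Schwartz, because $\ker A_1\cap\ker A_2=\{0\}$. The integral over $w$ of the triangular form of $F_0^w,F_1^w,F_2^w$ equals
$$c_d\,\rho^{2d}\big\langle K,\ e^{-2|t|^2/(3\rho^2)}\Phi(t)\big\rangle,\qquad c_d>0.$$
Also $\int\|F_v^w\|_{p_v}^{p_v}\,dw=c_{d,p_v}\,\rho^{2d}\|f_v\|_{p_v}^{p_v}$. Apply Theorem 2 and Hölder's inequality in $w$, divide by $\rho^{2d}$, and let $\rho\to\infty$. $\square$

## 6. Proof of Theorem 3

*Step 1: counting increments.* Let $\varphi$ be a real Schwartz function whose Fourier transform is compactly supported and constant near $0$. Put $\varphi_s=s^{-d/2}\varphi(\cdot/\sqrt s)$. The kernels $k_s=s\,\partial_s\varphi_s$ satisfy the hypothesis of Lemma 4, with $m_s(\xi)=\frac12\xi\cdot\nabla\widehat\varphi(\xi)$.

For an integer $J\ge2$ and a finite set $\Sigma\subset(0,\infty)$, define
$$\mathcal V_{J,\Sigma}(u)=\max\Big\{\sum_{j=1}^J|u_{s_j}-u_{s_{j-1}}|:\ s_0\le\dots\le s_J\text{ in }\Sigma\Big\}.$$
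Let $F_1,F_2$ be bounded by $1$ and supported in $[-3\rho,3\rho]^{2d}$. Put $E=[-\rho,\rho]^{2d}$ and
$$u_s(x,y)=\int F_1(y,z)F_2(z,x)\varphi_s(x+y+z)\,dz .$$
We claim that
$$\int_E\mathcal V_{J,\Sigma}(u(x,y))\,dx\,dy\lesssim_\varphi|E|\,J^{1/2}(\log J)^2. \tag{22}$$

Choose measurable maximizers $s_j(x,y)$, and let $\epsilon_j(x,y)$ be the signs of the corresponding increments. The left side of (22) equals
$$\int_0^\infty\!\!\iiint F_0^sF_1F_2\,k_s(x+y+z)\,dx\,dy\,dz\,\frac{ds}s,\qquad F_0^s=1_E\sum_{j=1}^J\epsilon_j1_{(s_{j-1},s_j]}(s).$$
Mollify $F_0^s$ in $s$. The result is bounded by $1_E$, and its total variation in $s$ is at most $2J\,1_E$. So Proposition 5 applies with $\alpha=1$, $H=J$ and $a=(6\rho)^{2d}$. Apply Lemma 4 and remove the mollification by dominated convergence. This proves (22).

*Step 2: flows.* Let $T,S$ be commuting, jointly measurable, measure-preserving actions of $\mathbb R^d$ on a probability space. For $|f|,|g|\le1$, put
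$$\mathcal A_s(\omega)=\int f(T^t\omega)g(S^t\omega)\varphi_s(t)\,dt .$$
Following Calderón's transference method, apply (22) to
$$F_1(y,z)=f(T^{y+z}S^{-y}\omega),\qquad F_2(z,x)=g(T^{-x}S^{x+z}\omega),$$
both restricted to $[-3\rho,3\rho]^{2d}$. For $(x,y)\in E$,
$$|u_s(x,y)-\mathcal A_s(T^{-x}S^{-y}\omega)|\le\int_{|t|>\rho}|\varphi_s(t)|\,dt .$$
Integrate (22) in $\omega$, divide by $|E|$, and let $\rho\to\infty$. We obtain
$$\int\mathcal V_{J,\Sigma}(\mathcal A(\omega))\,d\omega\lesssim_\varphi J^{1/2}(\log J)^2 .$$
Let $\Sigma$ increase to the positive rationals. Since $\mathcal A_s(\omega)$ is continuous in $s$, it follows that
$$J\int\Big(\limsup_{s\to\infty}\mathcal A_s-\liminf_{s\to\infty}\mathcal A_s\Big)\,d\omega\lesssim_\varphi J^{1/2}(\log J)^2 .$$
Letting $J\to\infty$ shows that $\mathcal A_s$ converges almost everywhere.

The admissible functions $\varphi$ are dense in real $L^1(\mathbb R^d)$. Indeed, one of them has integral $1$, and those whose Fourier transform vanishes near $0$ are dense among functions of mean zero. Since $|\mathcal A_s|\le\|\varphi\|_1$, almost everywhere convergence extends to $\varphi=1_{[0,1]^d}$.

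*Step 3: discrete actions.* Given commuting $\mathbb Z^d$-actions on $X$, define commuting flows on $X\times[0,1)^d\times[0,1)^d$ by
$$\widetilde T^t(\omega,a,b)=(T^{\lfloor a+t\rfloor}\omega,\{a+t\},b),\qquad\widetilde S^t(\omega,a,b)=(S^{\lfloor b+t\rfloor}\omega,a,\{b+t\}).$$
Integer and fractional parts are taken coordinatewise. For $|f|,|g|\le1$, apply Step 2 to the functions $f(\omega)1_{[0,1/2)^d}(a)$ and $g(\omega)$.

Suppose $b-a\in(0,1/2)^d$. Then $\{a+t\}\in[0,1/2)^d$ implies $\lfloor b+t\rfloor=\lfloor a+t\rfloor$. So the continuous average over $[0,N]^d$ equals $2^{-d}$ times the discrete average in Theorem 3, up to $O(1/N)$. Such pairs $(a,b)$ form a set of positive measure. Fubini's theorem now proves Theorem 3 for bounded functions.

*Step 4: unbounded functions.* By Hölder's inequality and the linear pointwise ergodic theorem, the limit superior of the absolute values of the averages is at most
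$$\mathbb E(|f|^p\mid\mathcal I_T)^{1/p}\ \mathbb E(|g|^{p'}\mid\mathcal I_S)^{1/p'}.$$
Here $\mathcal I_T,\mathcal I_S$ are the invariant $\sigma$-algebras, and a factor with infinite exponent is read as a supremum norm. Apply this bound to the errors made by truncating $f$ and $g$ at height $k$. The resulting bounds tend to zero almost everywhere as $k\to\infty$. $\square$

For two commuting transformations, invertibility is not needed. Convergence depends only on the law of the stationary array $\big((f,g)(T^nS^m\omega)\big)_{n,m\ge0}$. By Kolmogorov's extension theorem, this array extends to a stationary array indexed by $\mathbb Z^2$.
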